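# A linear threshold for the Ehrhart–Khovanskiĭ theorem, and the regularity of toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jelínek and Klazar proved that the number of colors that an additive coloring takes on the lattice points of a dilated lattice polytope $nP\subset\mathbb R^k$ is eventually a polynomial $En^d/d!+\cdots$. We show that for cancellative colorings this holds for all $n\ge(d+1)kE$. The order $kE$ is optimal for each fixed $d\ge2$, and no such bound exists without cancellation. We also prove a multivariate version. For a finite set $A\subset\mathbb Z^d$ whose convex hull has normalized volume $D\ge 2$, the size and the structure of the $n$-fold sumset stabilize once $n>(d+1)(D-2)$. Finally, every projective toric variety of dimension $d$ and degree $D\ge2$ has Castelnuovo–Mumford regularity at most $(d+1)(D-2)+2$, and less than $3D^2$.

## 1. Introduction

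Write $\mathbb N=\{0,1,\dots\}$, and write $n*A$ for the $n$-fold sumset of $A$. A coloring $\chi$ of $\mathbb N^k$ is *additive* if $\chi(a+b)$ depends only on $\chi(a)$ and $\chi(b)$. The colors then form a commutative monoid. We call $\chi$ *cancellative* if this monoid is cancellative, that is, if $\chi$ extends to a homomorphism from $\mathbb Z^k$ to an abelian group.

Let $A$ be a finite nonempty subset of an abelian group, and let $\Lambda$ be the group generated by $A-A$. Put
$$d(A)=\operatorname{rank}\Lambda,\qquad D(A)=|\Lambda_{\rm tors}|\cdot d(A)!\cdot\operatorname{vol}(\operatorname{conv}A).$$
Here the convex hull is taken after tensoring with $\mathbb R$, and the image of $\Lambda$ has covolume 1.

### Previous results

**Colorings.** Jelínek and Klazar [JK, Theorem 2.1] proved that $|\chi(nP\cap\mathbb Z^k)|$ is a polynomial for large $n$, for every additive coloring $\chi$ and every polytope $P$ with vertices in $\mathbb N^k$. This unifies Ehrhart's theorem for large $n$ with Khovanskiĭ's theorem [Kh] on $|n*A|$. Their proof gives no threshold, and they ask for a multivariate generalization.

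**Sumsets.** Let $A\subset\mathbb Z^d$ with $\Lambda=\mathbb Z^d$, and let $D=D(A)$. The first general thresholds are due to Granville, Shakan and Walker [GShW]. The best are due to Granville, Smith and Walker [GSmW], who proved the following.

- The size $|n*A|$ is polynomial for $n\ge|A|^2V-|A|+1$. Here $V\le D$ is the largest normalized volume of a simplex with vertices in $A$.
- The structural identity (1) below holds for $n\ge(d+1)(\nu-d)D^2$, where $\nu$ is the number of vertices of $\operatorname{conv}A$. They also give finer versions involving further parameters.

They expect $n\ge D$ to suffice in both cases. If $|A|=d+2$, the first threshold is exactly $D-d-1$ [CG]. Bounds of order $(d+1)D$ were known when $\operatorname{conv}A$ is a simplex [CG, GShW].

**Regularity.** Let $I_A$ be the homogeneous ideal of the projective toric variety defined by $A$. This variety need not be normal. It has dimension $d$, degree $D$ and codimension $c=|A|-d-1$. The Eisenbud–Goto conjecture $\operatorname{reg}I_A\le D-c+1$ is open. For general prime ideals, no polynomial in the degree bounds the regularity [MP].

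The best general toric bound has been Sturmfels' $\operatorname{reg}I_A\le|A|\,c\,D$ [S1, Theorem 4.5], improved by a factor of 2 in [PS]. In terms of $D$ alone, Caviglia and Hilmer [CH] recently proved $\operatorname{reg}I_A\le D^D(D-1)$. When $\operatorname{conv}A$ is a simplex, a bound of order $(d+1)(D-c)$ is known [HS].

### New results

**Theorem 1.** *Let $k\ge1$, let $P$ be a polytope with vertices in $\mathbb N^k$, and let $\chi$ be a cancellative additive coloring. Let $p(n)=En^d/d!+\cdots$ be the polynomial, of degree $d$, that eventually equals $f(n)=|\chi(nP\cap\mathbb Z^k)|$. Then*
$$f(n)=p(n)\qquad\text{for all } n>(d+1)(kE-1).$$
*For every $k\equiv1\pmod 4$ with $k\ge9$ and every even $E\ge4$, there is an example with $d=2$ in which $f(n)\neq p(n)$ at $n=(k-1)E/8-2$.*

Cancellation cannot be dropped. For $P=[1,2]$ and $\chi(x)=\min(x,t)$ with $t\ge2$, we have $p=1$ but $f(t-1)=2$.

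**Theorem 2.** *Let $P_1,\dots,P_l$ be polytopes with vertices in $\mathbb N^k$, where $k\ge 1$. Let $\chi$ be an additive coloring, and put*
$$f(n_1,\dots,n_l)=|\chi((n_1P_1+\dots+n_lP_l)\cap\mathbb Z^k)|.$$
*There are constants $c_i$ such that, after fixing any of the variables at any values, $f$ is a polynomial in the remaining variables on the region where each of them satisfies $n_i>c_i$. If $\chi$ is cancellative, one can take*
$$c_i=(d(A_i)+1)\big((k+l-1)D(A)-1\big),$$
*where $A_i=\chi(P_i\cap\mathbb Z^k)\times\{e_i\}$, the $e_i$ are the unit vectors of $\mathbb Z^l$, and $A=\bigcup_i A_i$.*

The qualitative part of Theorem 2 is a standard Hilbert series argument. The substance is the explicit value of $c_i$.

**Theorem 3.** *Let $A$ be a finite subset of an abelian group, with $d=d(A)$ and $D=D(A)\ge2$. Then $|n*A|$ agrees with its Khovanskiĭ polynomial for all $n>(d+1)(D-2)$. If $A\subset\mathbb Z^d$, then for the same $n$,*
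$$n*A=\bigcap_{v\text{ vertex of }\operatorname{conv}A}\big(nv+\mathbb N(A-v)\big).\tag{1}$$

Here $\mathbb NX$ denotes the monoid generated by $X$. If $D=1$, both statements are trivial for all $n$.

Theorem 3 gives both bounds expected in [GSmW] up to the factor $d+1$. The structural threshold drops from quadratic to linear in the volume. For the size threshold, the factor $|A|^2$ disappears in each fixed dimension, since $D\le d^dV$. The bound of [GSmW] can still be the smaller one when $V$ is much less than $D$.

**Theorem 4.** *Over any field, the ideal of a projective toric variety of dimension $d$ and degree $D\ge2$ satisfies*
$$\operatorname{reg}I_A\le(d+1)(D-2)+2\qquad\text{and}\qquad\operatorname{reg}I_A\le3(D-1)(D-2)+2.$$

The first inequality is exactly Mumford's bound for *smooth* varieties in characteristic zero [BM]. Here the singularities are arbitrary. We do not remove the factor $d+1$, so the toric Eisenbud–Goto conjecture remains open.

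### Method

The main step is a division theorem (Theorem 3.2). It says that if an element of $\mathbb NA$ has a nonnegative *real* representation using $v$ more than $D-1$ times, then it has an integral representation using $v$.

For a simplex, such statements follow from the pigeonhole principle in a finite group, as in [Go, HS, CG]. We replace the group by a set of $D$ states spread over a triangulation, and the pigeonhole principle by Hall's marriage theorem. Lexicographic representatives come from [NR]. Their link with triangulations comes from [S2, Chapter 8]. Proposition 3.1 is a combinatorial counterpart of the description of initial terms of toric Chow forms in [KSZ].

## 2. Lexicographic triangulations

In Sections 2–4, $\Gamma$ is a finitely generated abelian group with a homomorphism $\deg:\Gamma\to\mathbb Z$, and $A\subset\Gamma$ is a finite nonempty set of elements of degree 1. Any finite set takes this form when we replace it by $A\times\{1\}$. This changes neither $d=d(A)$ nor $D=D(A)$.

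Let $G=\mathbb ZA$ and $r=d+1$. Write $\bar g$ for the image of $g$ in $\Gamma\otimes\mathbb R$. Let $C$ be the cone generated by the $\bar a$ for $a\in A$; it spans a space of dimension $r$. For $x\in\mathbb Z^A$ and $y\in\mathbb R^A$, put
$$Ax=\sum_a x_aa\in G,\qquad \bar Ay=\sum_a y_a\bar a.$$
A *relation* is a vector $\rho\in\mathbb R^A$ with $\bar A\rho=0$.

A set $\sigma\subset A$ is *independent* if the family $(\bar a)_{a\in\sigma}$ is linearly independent. It is a *basis* if also $|\sigma|=r$. For a basis, put $[\sigma]=[G:\mathbb Z\sigma]$. Normalize volume on the span of $C$ so that each simplex $\operatorname{conv}(0,\bar\sigma)$ has volume $[\sigma]$. Then
$$\Delta=\{z\in C:\deg z\le1\}$$
has volume $D$. The *open cone* of $\sigma$ is the set of strictly positive combinations of $\bar\sigma$.

Fix a total order on $A$, and let $\prec$ be the lexicographic order on $\mathbb R^A$. For $z\in C$, let $\lambda(z)$ be the $\prec$-largest point of the polytope $\{y\ge0:\bar Ay=z\}$. Call $\sigma\subset A$ *good* if no relation $\rho\succ0$ is nonnegative outside $\sigma$. Then a vector $y\ge0$ equals $\lambda(\bar Ay)$ if and only if its support is good.

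Subsets of good sets are good. Good sets are independent, since one of $\pm\rho$ is $\succ0$ for each relation $\rho\neq0$. Let $T$ be the set of good bases.

**Lemma 2.1.** *Let $v$ be the first element of $A$.*

(a) *The open cones of the $\sigma\in T$ are disjoint, and $\sum_{\sigma\in T}[\sigma]=D$.*

(b) *Every $\sigma\in T$ contains $v$. If $\ell_\sigma(z)$ denotes the $v$-coordinate of $z$ in the basis $\sigma$, then $\ell_\sigma\ge0$ on $C$.*

(c) *For all $z\in C$ we have $\sum_{\sigma\in T}[\sigma]\,\ell_\sigma(z)\le D\deg z$.*

(d) *$|n*A|=(D+o(1))\,n^d/d!$.*

*Proof.* (a) A point $z$ lies in the open cone of $\sigma\in T$ exactly when $\operatorname{supp}\lambda(z)=\sigma$. So these cones are disjoint, and they cover $C$ outside finitely many proper subspaces. Intersect with $\Delta$ and take volumes.

(b) For $a\notin\sigma$, let $\rho_a$ be the relation supported on $\sigma\cup\{a\}$ with $a$-coordinate 1. Goodness gives $\rho_a\prec0$. If $v\notin\sigma$, then $\rho_v\succ0$, which is impossible. So $v\in\sigma$. The first coordinate of $\rho_a$ is then $-\ell_\sigma(\bar a)$, so $\ell_\sigma(\bar a)\ge0$.

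(c) We may assume $\deg z=1$. Then $[\sigma]\ell_\sigma(z)$ is the volume of the simplex with vertices $0$, $z$ and the $\bar a$ for $a\in\sigma\setminus\{v\}$. These simplices lie in $\Delta$, so it suffices to show that those with $\ell_\sigma(z)>0$ have disjoint interiors.

An interior point has the form $u=tz+u'$, with $u'$ in the open cone of $\sigma\setminus\{v\}$. Since $\ell_\sigma\ge0$ on $C$ and $\ell_\sigma(u')=0$, the number $t$ is the largest one with $u-tz\in C$. Thus $u$ determines $u'$, and $u'$ determines $\sigma\setminus\{v\}=\operatorname{supp}\lambda(u')$.

(d) This goes back to [Kh]. The upper bound follows by counting all $g\in G$ of degree $n$ with $\bar g\in C$.

For the lower bound, let $\sigma\in T$. The monoid $\mathbb NA$ surjects onto the finite group $G/\mathbb Z\sigma$. So each coset contains a set $s+\mathbb N\sigma\subset\mathbb NA$. This set has $(1+o(1))n^d/d!$ elements of degree $n$ lying over the open cone of $\sigma$. Sum over the cosets and over $\sigma$, using (a). ∎

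## 3. The division theorem

Call $x\in\mathbb N^A$ *optimal* if it is $\prec$-largest in the finite set $\{x'\in\mathbb N^A:Ax'=Ax\}$.

**Proposition 3.1.** *Let $x$ be optimal. There are integers $0\le m_\sigma\le[\sigma]$, for $\sigma\in T$, with sum $m\ge1$, such that*
$$\sum_{a\notin\tau}x_a\le m-1,\qquad\text{where }\ \tau=\bigcap_{m_\sigma>0}\sigma.$$

*Proof.* Choose $\xi$ in the span of $C$ so that no point $\xi+\bar g$, with $g\in G$, lies in a proper subspace spanned by a subset of $\bar A$. This excludes only a set of measure zero.

A *state* is a pair $s=(\sigma,q)\in T\times G$ such that all coordinates of $\xi+\bar q$ in the basis $\sigma$ lie in $[0,1)$. Let $\mu(s)\in\mathbb R^A$ be this coordinate vector, extended by zero. By the choice of $\xi$, its support is exactly $\sigma$. Each coset of $\mathbb Z\sigma$ gives exactly one state, so there are $[\sigma]$ states with first component $\sigma$.

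Given a state $s=(\sigma,q)$ and an element $a\in A\setminus\sigma$, we define a new state. By the choice of $\xi$, the vector $y=\lambda(\xi+\bar q+\bar a)$ has as its support some $\sigma'\in T$. Let $o=\lfloor y\rfloor\in\mathbb N^A$, taken coordinatewise. Then $s'=(\sigma',q')$ with $q'=q+a-Ao$ is a state, and $y=\mu(s')+o$.

The nonnegative vector $\mu(s)+e_a$ represents the same point as $y$. Its support has $r+1$ elements, so it differs from $y$. Therefore
$$q+a=q'+Ao,\qquad\mu(s)+e_a\prec\mu(s')+o.\tag{2}$$

Now take $x_a$ tokens of type $a$, for each $a\in A$. Join each state $(\sigma,q)$ to all tokens whose type is not in $\sigma$. We claim that no matching in this bipartite graph covers all the states.

Suppose one does. Applying the construction above to each state and the type of its token gives a map from the finite set of states to itself. This map has a cycle. Let $a_1,\dots,a_t$ and $o_1,\dots,o_t$ be the data along the cycle. Its tokens are distinct, so $\sum_j e_{a_j}\le x$ coordinatewise. Summing (2) around the cycle gives
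$$\sum_j a_j=A\sum_j o_j,\qquad\sum_j e_{a_j}\prec\sum_j o_j.$$
Hence $x'=x-\sum_j e_{a_j}+\sum_j o_j$ lies in $\mathbb N^A$ and satisfies $Ax'=Ax$ and $x'\succ x$. This contradicts optimality and proves the claim.

By Hall's theorem, some nonempty set $Q$ of states has fewer than $|Q|$ neighbors. Let $m_\sigma$ be the number of states in $Q$ with first component $\sigma$. The neighbors of $Q$ are exactly the tokens whose type is not in $\tau$. ∎

Let $h\in\mathbb N$, and let $B\subset\Gamma$ be a finite set with $\bar\beta\in C$ and $\deg\beta\le h$ for all $\beta\in B$. Put
$$M=B+\mathbb NA,\qquad\gamma=\begin{cases}D-1&\text{if }h=0,\\ hD&\text{if }h\ge1.\end{cases}\tag{3}$$

**Theorem 3.2 (division).** *Let $g\in M$ and $v\in A$. If $\bar g=\bar Ay$ for a real vector $y\ge0$ with $y_v>\gamma$, then $g-v\in M$.*

*Proof.* Order $A$ with $v$ first. Write $g=\beta+Ax$ with $\beta\in B$ and $x$ optimal. If $x_v\ge1$ we are done, so suppose $x_v=0$. Take $m_\sigma$, $m$ and $\tau$ from Proposition 3.1, and put
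$$z=\bar\beta+\sum_{a\notin\tau}x_a\bar a.$$
Then $z\in C$ and $\deg z\le h+m-1$.

If $m_\sigma>0$, then $\bar g-z$ is a combination of elements of $\tau\setminus\{v\}\subset\sigma\setminus\{v\}$. So $\ell_\sigma(z)=\ell_\sigma(\bar g)\ge y_v$, by Lemma 2.1(b). Lemma 2.1(b) and (c) now give
$$m\,y_v\le\sum_{\sigma\in T}m_\sigma\ell_\sigma(z)\le\sum_{\sigma\in T}[\sigma]\ell_\sigma(z)\le D(h+m-1).$$
Thus $y_v\le D+D(h-1)/m$. Since $1\le m\le D$, the right side is at most $\gamma$ in both cases of (3). This is a contradiction. ∎

## 4. Vanishing of local cohomology

Keep the notation (3), and assume $\gamma\ge1$. Let $F$ be a field. The vector space $F[M]$ with basis $M$ is a $\Gamma$-graded module over $F[X_a:a\in A]$, where $X_a$ acts by adding $a$.

Fix a nonempty subset $A'\subset A$, the ideal $\mathfrak m'=(X_a:a\in A')$, and an element $b\in\Gamma$. The localization of $F[M]$ at $\prod_{a\in J}X_a$ is $F[M-\mathbb NJ]$. So the Čech complex computing $H^\bullet_{\mathfrak m'}(F[M])_b$ has one basis vector $\epsilon_J$, in cohomological degree $|J|$, for each $J$ in the upward closed family
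$$\nabla=\{J\subset A':b\in M-\mathbb NJ\}.$$
The differential is exterior multiplication by $\sum_{a\in A'}\epsilon_a$.

Let $1_J$ be the indicator vector of $J$, and put $a_J=A1_J$. Fix a positive integer $N$ such that $b+Na_J\in M$ for all $J\in\nabla$. Every large $N$ has this property. Fix any order on $A$. For $J\in\nabla$, put
$$y(J)=\lambda(\bar b+N\bar a_J)-N1_J.$$
This is the $\prec$-largest point of the polytope
$$Y_J=\{y:\bar Ay=\bar b,\ y\ge-N1_J\}.$$
The set of coordinates where $y(J)$ is positive is independent.

**Lemma 4.1.** *Let $J,J'\in\nabla$.*

(a) *If $J\subset J'$, then $y(J)\preceq y(J')$.*

(b) *If $y(J)$ is positive on the symmetric difference of $J$ and $J'$, then $y(J')=y(J)$.*

(c) *If $v\in J$ and $y(J)_v>\gamma-1$, then $J\setminus\{v\}\in\nabla$.*

*Proof.* (a) We have $Y_J\subset Y_{J'}$.

(b) The polytopes $Y_J$ and $Y_{J'}$ coincide near $y(J)$. A local lexicographic maximum on a convex set is a global one.

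(c) Let $L=J\setminus\{v\}$ and $g_t=b+Na_L+tv$. Then $g_N\in M$. For $t\ge1$, the point $\bar g_t$ is represented by the nonnegative vector $y(J)+N1_L+te_v$, whose $v$-coordinate exceeds $\gamma$. Applying Theorem 3.2 for $t=N,\dots,1$ gives $g_0\in M$. ∎

By (a), the families $\{J\in\nabla:y(J)\succeq y\}$ span subcomplexes. They form a finite filtration. Its nonzero subquotients $\mathcal C_y$ have bases indexed by
$$\nabla_y=\{J\in\nabla:y(J)=y\}.$$

Suppose $y_v>\gamma-1$ for some $v\in A'$. Then $y_v>0$, and by (b) and (c) the family $\nabla_y$ is closed under adding and removing $v$. Contraction with $\epsilon_v$ is then a homotopy between the identity of $\mathcal C_y$ and zero. Hence
$$\mathcal C_y\text{ is exact if }y_v>\gamma-1\text{ for some }v\in A'.\tag{4}$$

**Proposition 4.2.** *Suppose a homomorphism $\delta:\Gamma\to\mathbb Z$ equals $1$ on $A'$ and $0$ on $A\setminus A'$. If $\delta(b)>(d(A')+1)(\gamma-1)$, then $H^i_{\mathfrak m'}(F[M])_b=0$ for all $i$.*

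*Proof.* Each $y=y(J)$ satisfies $\sum_{a\in A'}y_a=\delta(b)$. At most $d(A')+1$ of these terms are positive. So one of them exceeds $\gamma-1$, and every $\mathcal C_y$ is exact by (4). ∎

## 5. Proofs of Theorems 1–3

We use the Grothendieck–Serre formula [BH, Theorem 4.4.3]. Let $U$ be a finitely generated graded module over a standard graded polynomial ring with homogeneous maximal ideal $\mathfrak m$, and let $p_U$ be its Hilbert polynomial. Then, for all $n$,
$$\dim U_n-p_U(n)=\sum_i(-1)^i\dim H^i_{\mathfrak m}(U)_n.\tag{5}$$

### Proof of Theorem 3

Apply Proposition 4.2 to $\hat A=A\times\{1\}$, with $B=\{0\}$, $\gamma=D-1$, $A'=\hat A$ and $\delta=\deg$. The first assertion follows from (5).

The left side of (1) is clearly contained in the right side. Conversely, let $x$ lie in the right side, and put $b=(x,n)$. The point $x$ lies in the tangent cone of $n\operatorname{conv}A$ at every vertex, so it lies in $n\operatorname{conv}A$. By Carathéodory's theorem, $b$ is a nonnegative real combination of at most $d+1$ vectors $\hat v=(v,1)$ with $v$ a vertex. One of them has coefficient at least $n/(d+1)>D-2$.

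For this $v$, the assumption on $x$ gives $b+t\hat v\in\mathbb N\hat A$ for some $t\ge0$. While $t\ge1$, Theorem 3.2 lets us decrease $t$ by one. Hence $b\in\mathbb N\hat A$, that is, $x\in n*A$. ∎

### Proof of Theorem 2

The cone
$$\mathcal P=\Big\{(x,n)\in\mathbb R^k\times\mathbb R^l_{\ge0}:x\in\sum_i n_iP_i\Big\}$$
is generated by the vectors $(u,e_i)$ with $u\in P_i\cap\mathbb Z^k$. Put $\deg(x,n)=\sum_i n_i$.

We argue as in [JK, Lemma 2.6]. Each lattice point of $\mathcal P$ is a nonnegative combination of at most $k+l$ generators. Removing the integer parts of the coefficients leaves a lattice point of $\mathcal P$ of degree at most $h=k+l-1$.

Let $M$ be the image of $\mathcal P\cap\mathbb Z^{k+l}$ under $(x,n)\mapsto(\chi(x),n)$. Let $B$ be the image of the points of degree at most $h$. Then $M=B+\mathbb NA$, and $f(n)$ counts the elements of $M$ with second component $n$.

For any additive $\chi$, the space $F[M]$ is therefore a finitely generated $\mathbb N^l$-graded module over $F[X_a:a\in A]$. Its Hilbert series $\sum_n f(n)t^n$ is a polynomial divided by $\prod_i(1-t_i)^{|A_i|}$. Expanding the denominator gives the first assertion, as in [JK, Proposition 2.9].

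Now let $\chi$ be cancellative. We are then in the setting (3), with $\gamma=hD(A)$. Fix $i$, and fix the values $n_j$ for all $j\ne i$. The corresponding part $U$ of $F[M]$ is a finitely generated module over $F[X_a:a\in A_i]$, graded by $n_i$. It is a direct summand of $F[M]$ over this ring. Apply Proposition 4.2 with $A'=A_i$ and $\delta=n_i$. By (5), $f$ is a polynomial in $n_i$, of degree less than $|A_i|$, for $n_i>c_i$.

Neither $c_i$ nor this degree bound depends on the other variables. Lagrange interpolation in each unfixed variable in turn shows that $f$ is jointly polynomial in those variables on the stated region. ∎

### Proof of Theorem 1

Take $l=1$ in the preceding proof. Since $0\in B$ and $|n*A|$ is nondecreasing,
$$|n*A|\le f(n)\le|B|\,|n*A|.$$
By Lemma 2.1(d), $d(A)=d$ and $D(A)\le E$. The threshold now follows from Theorem 2.

For the example, let $h\ge2$ and $m\ge1$. Take $\mathbb Z^{4h+2}$ with basis $w_0,w_1,u_1,\dots,u_{2h},u'_1,\dots,u'_{2h}$. Enlarge it to a lattice $\Omega$ by adjoining
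$$\alpha=\tfrac12\sum_i u_i,\qquad\alpha'=\tfrac12\sum_i u'_i.$$
Let $P$ be the convex hull of the basis vectors. Define a homomorphism $\chi:\Omega\to\mathbb Z^2\times\mathbb Z/2$ by
$$w_0\mapsto(0,0,0),\quad w_1\mapsto(1,0,0),\quad u_i\mapsto(0,1,0),\quad u'_i\mapsto(m,1,0),$$
$$\alpha\mapsto(0,h,1),\qquad\alpha'\mapsto(hm,h,1).$$
Lattice translations of $P$ do not change $f$. So we may regard $P$ as a polytope with vertices in $\mathbb N^k$, where $k=4h+1$.

The points of $\Omega$ in the cone over $P$ form the set $\mathbb N^{4h+2}+\{0,\alpha,\alpha',\alpha+\alpha'\}$. Hence the colors on $nP$ with last coordinate $0$ form a copy of $n*A_0$, where
$$A_0=\{(0,0),(1,0),(0,1),(m,1)\}.$$
For $0\le j\le n$, row $j$ of this set is the union of the integer intervals $[im,\,im+n-j]$ over $0\le i\le j$. The colors with last coordinate $1$ have the same description, restricted to $j\ge h$ and $i\in[0,j-h]\cup[h,j]$.

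Let $n\ge n_0=h(m+1)-2$. For $j\le2h-2$ we have $n-j\ge m-1$, so consecutive intervals in row $j$ leave no gap. For $j\ge2h-1$ the restriction on $i$ is vacuous. Counting the missing points gives
$$f(n)=2|n*A_0|-\sum_{j=0}^{h-1}(jm+n-j+1)-\sum_{j=h}^{2h-2}\max\{0,\ (2h-j)m+j-1-n\}.$$

The function $|n*A_0|$ is the Hilbert function of a surface of degree $m+1$ in $\mathbb P^3$, so it is polynomial for $n\ge m-2$. The last sum vanishes for $n>n_0$ and is positive at $n=n_0$. Thus $d=2$, $E=2(m+1)$ and $f(n_0)\ne p(n_0)$. Finally, $n_0=(k-1)E/8-2$. ∎

To raise $d$, take a lattice pyramid over $P$ and color its apex by a new free generator. This replaces $f(n)$ by $\sum_{t\le n}f(t)$. It raises $k$ and $d$ by one, preserves $E$, and lowers the last exceptional $n$ by one. So the order $kE$ is optimal for every fixed $d\ge2$.

## 6. Proof of Theorem 4

We use the setting of Sections 2–4 with $\Gamma=G$, $M=S=\mathbb NA$, $A'=A$ and $D\ge2$. Thus $\gamma=D-1$. Write $\mathfrak m$ for $\mathfrak m'$. We first extend the division theorem to several coordinates.

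**Lemma 6.1.** *Let $K\subset A$ be nonempty and independent. Suppose $g\in S-\mathbb NK$, but $g\notin S-\mathbb N(K\setminus\{v\})$ for every $v\in K$. If $\bar g=\bar Ay$ with $y\ge0$, then $\sum_{v\in K}y_v\le D-2$.*

*Proof.* Let $\pi$ be the quotient map from $G$ by the subgroup generated by $K-K$. Let $w$ be the common image of the elements of $K$.

We claim that $D(\pi A)\le D$. Order $\pi A$ with $w$ first, and let $\sigma'$ be a good basis of $\pi A$. It contains $w$ by Lemma 2.1(b). Form $\sigma\subset A$ from $K$ and one preimage of each element of $\sigma'\setminus\{w\}$. Then $|\sigma|=r$ and $\mathbb Z\sigma=\pi^{-1}(\mathbb Z\sigma')$. So $\sigma$ is a basis and $[\sigma]=[\sigma']$. The open cones of these bases are disjoint, since they project into disjoint open cones. Comparing volumes proves the claim.

Suppose $\sum_{v\in K}y_v>D-2$. We have $\pi g+tw\in\pi S$ for some $t\ge0$. For every $t\ge1$, this element has a nonnegative real representation whose $w$-coordinate exceeds $D-1$. Repeated use of Theorem 3.2 for $\pi A$ gives $\pi g\in\pi S$.

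Hence $g=Ax$ for some $x\in\mathbb Z^A$ that is nonnegative outside $K$ and has $\sum_{v\in K}x_v\ge0$. Some $v\in K$ has $x_v\ge0$. Then $g\in S-\mathbb N(K\setminus\{v\})$, a contradiction. ∎

**Proposition 6.2.** *If $1\le i\le r$ and $H^i_{\mathfrak m}(F[S])_b\ne0$, then $\deg b\le(r+1-i)(D-2)$.*

*Proof.* We may assume $\deg b>0$. Take $N>rD$ in Section 4, and choose $y$ with $H^i(\mathcal C_y)\ne0$. Let $W=\{a:y_a>0\}$.

By (4), all coordinates of $y$ are at most $D-2$. Since $|W|\le r$ and $\sum_a y_a>0$, all coordinates exceed $-N$. So for every $J\in\nabla_y$, the set $J\cup W$ is the support of $y+N1_J$, and it is therefore independent.

Filter $\mathcal C_y$ by $|J\setminus W|$. The subquotients split as direct sums according to the set $L=J\setminus W$. Choose $L$ whose summand has nonzero $H^i$. Then $|L|+|W|\le r$. By Lemma 4.1(b), the basis of this summand is indexed by the upward closed family
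$$\mathcal U=\{K\subset W:L\cup K\in\nabla\}.$$

Let $\mathfrak a\subset F[X_a:a\in W]$ be the ideal generated by the monomials $X_K=\prod_{a\in K}X_a$ with $K\in\mathcal U$. In multidegree $1_W$, the Koszul complex of the variables with coefficients in $\mathfrak a$ has basis $\epsilon_{W\setminus K}\otimes X_K$, for $K\in\mathcal U$. Up to reindexing and signs of basis vectors, it is our summand. Therefore
$$\operatorname{Tor}_j(\mathfrak a,F)_{1_W}\ne0\qquad\text{for } j=|W|+|L|-i\le r-i.$$

The Taylor resolution shows that every multidegree of $\operatorname{Tor}_j(\mathfrak a,F)$ is the least common multiple of $j+1$ minimal generators of $\mathfrak a$. So $W$ is a union of at most $r+1-i$ minimal members of $\mathcal U$. These are nonempty, because $W$ is.

For each such member $K$, apply Lemma 6.1 to $g=b+Na_L$ and its representation $y+N1_L\ge0$. The hypotheses hold by the choice of $N$ and the minimality of $K$. We obtain $\sum_{v\in K}y_v\le D-2$. Hence
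$$\deg b\le\sum_{v\in W}y_v\le(r+1-i)(D-2).\qquad\blacksquare$$

**Lemma 6.3.** *Suppose $G$ is torsion-free and every element of $A$ lies in the support of some relation. Then $r\le3(D-1)$.*

*Proof.* Let $c=|A|-r$. The complex projective toric variety of $A$ is irreducible and lies in no hyperplane. The classical inequality between degree and codimension gives $c\le D-1$.

Choose a basis $\rho_1,\dots,\rho_c$ of the space of relations in reduced echelon form. The sets
$$Z_j=\operatorname{supp}\rho_j\setminus\bigcup_{i<j}\operatorname{supp}\rho_i$$
are nonempty and partition $A$. Choose $W_j\subset Z_j$ on which $\rho_j$ has constant sign, with $t_j=|W_j|\ge|Z_j|/2$.

Let $w,w'\in\prod_j W_j$. Suppose $y,y'\ge0$ satisfy $\bar Ay=\bar Ay'$, with $y_{w_j}=y'_{w'_j}=0$ for all $j$. We claim that $y=y'$. Otherwise write $y-y'=\sum_j\mu_j\rho_j$, and let $j$ be the largest index with $\mu_j\ne0$. On $W_j$ the vector $y-y'$ equals $\mu_j\rho_j$, so it has constant nonzero sign there. But it is at most $0$ at $w_j$ and at least $0$ at $w'_j$. This contradiction proves the claim.

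Taking $w=w'$ shows that each set $A\setminus\{w_1,\dots,w_c\}$ is a basis. Taking $w\neq w'$ shows that their open cones are disjoint. Each has index at least 1, so $\prod_j t_j\le D$. It follows that $\sum_j(t_j-1)\le D-1$, and
$$r=|A|-c\le2\sum_j(t_j-1)+c\le3(D-1).\qquad\blacksquare$$

*Proof of Theorem 4.* If $D=2$, the variety is a quadric hypersurface and $\operatorname{reg}I_A=2$. So let $D\ge3$.

The ring $F[S]$ is a domain of dimension $r=d+1$, so its local cohomology vanishes unless $1\le i\le r$. By Proposition 6.2,
$$\operatorname{reg}I_A=1+\operatorname{reg}F[S]\le1+\max_{1\le i\le r}\big((r+1-i)(D-2)+i\big)=r(D-2)+2.$$

For the second bound, delete the elements of $A$ that occur in no relation. This removes variables that do not occur in the minimal binomial generators of $I_A$. It changes neither the regularity nor the degree. Now combine the first bound with Lemma 6.3. ∎
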